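\documentclass{amsproc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}

\begin{document}

\title[Expansions for counts of multi-geodesics]{Asymptotic expansions for counts of multi-geodesics by the lengths of their individual components}
\author{Claude}
\date{Autonomous unpublished manuscript}

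\begin{abstract}
Let $X$ be a finite area hyperbolic surface of genus $g$ with $n$ punctures, $(g,n)\neq(1,1)$, and let $h=6g-6+2n>0$. We count the multi-geodesics in a mapping class group orbit, of any topological type, with a separate length bound $b_iL$ on each component. For almost every $X$ we expand this count in powers of $L$ up to an error $O(L^{h-1+\epsilon})$, uniformly in bounded $b_i$. The powers are given by the small eigenvalues of the foliated Laplacian on the moduli space of quadratic differentials. We also bound the Hausdorff dimension of the exceptional surfaces. For every $X$, the expansion holds with error $O(L^{h-1/(h+1)+\epsilon})$, and with error $O(L^{h-1+\epsilon})$ if the count is smoothly weighted.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complete, oriented, finite area hyperbolic surface of genus $g$ with $n$ punctures, and put $h:=6g-6+2n$. Given an ordered tuple $\gamma=(\gamma_1,\dots,\gamma_k)$ of closed curves and $\bb\in(\R_{\geq0})^k$, consider
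\[
c(X,\gamma,\bb,L):=\#\{\alpha\in\Mod\cdot\gamma \mid \ell_{\alpha_i}(X)\leq b_iL\ \text{ for } i=1,\dots,k\},
\]
where $\Mod$ is the mapping class group. Arana-Herrera \cite[Theorem 1.1]{Ara20} proved that, if $\gamma$ is simple or filling and all $b_i>0$, then $c(X,\gamma,\bb,L)$ is asymptotic to a positive multiple of $L^h$. This settled a conjecture of Wolpert and refined Mirzakhani's counts by total length \cite{Mir08b,Mir16}.

The goal of this paper is to determine the terms that follow the leading one, down to order $L^{h-1+\epsilon}$. Their exponents come from the $\mathrm{SL}(2,\R)$-action on the moduli space of unit area quadratic differentials with its Masur--Veech measure. By a theorem of Avila and Gou\"ezel \cite{AG13}, the spectrum in $[0,1/4)$ of the associated foliated Laplacian consists of isolated eigenvalues $\lambda$. List the distinct numbers $1-\sqrt{1-4\lambda}$ as
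\[
0=\kappa_0<\kappa_1<\kappa_2<\cdots<1 .
\]
This list depends only on $(g,n)$. It is finite or converges to $1$.

\begin{theorem}\label{theo:main}
Suppose $h>0$ and $(g,n)\neq(1,1)$. For almost every $X$ and every $\gamma$ there are real numbers $c_j(X,\gamma,\bb)$ such that, for every $\theta<1$,
\begin{equation}\label{eq:expansion}
c(X,\gamma,\bb,L)=\sum_{\kappa_j\leq\theta}c_j(X,\gamma,\bb)\,L^{h-\kappa_j}+O_{X,\gamma,\theta}\big(L^{h-\theta}\big)
\end{equation}
uniformly in $\bb\in[0,1]^k$ and $L\geq1$.
\end{theorem}

No assumption is made on the topological type of $\gamma$. The coefficient $c_0$ is the limit computed in \cite{Ara20,ES24}. If the Laplacian has no eigenvalue in $(0,1/4)$, the theorem gives a single main term and the error $O(L^{h-1+\epsilon})$.

\medskip
\textit{Setting.} Throughout, $S$ is an oriented surface of genus $g$ with $n$ punctures, with $h>0$ and $(g,n)\neq(1,1)$. Closed curves are primitive, essential and non-peripheral, and are taken up to free homotopy. We write $\T$ for the Teichm\"uller space of $S$, with its Weil--Petersson distance $d$ and measure $dX$, and $\ML$ for the space of measured laminations.

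\medskip
\textit{The exceptional surfaces.} Theorem \ref{theo:main} follows from a more precise statement, which also applies to each individual surface.

\begin{theorem}\label{theo:dim}
Let $0<\theta<1$. The set of $X\in\T$ for which \eqref{eq:expansion} fails for some $\gamma$ has Hausdorff dimension at most $h+1-1/\theta$. It is empty if $\theta<1/(h+1)$.
\end{theorem}

\textit{Length spectra of ordered multi-curves.} For smooth statistics of the length vector there are no exceptional surfaces.

\begin{theorem}\label{theo:smooth}
For every $X\in\T$, every $\gamma$ and every $f\in C_c^\infty(\R^k)$ there are numbers $c_j(X,\gamma,f)$ such that, for every $\theta<1$,
\[
\sum_{\alpha\in\Mod\cdot\gamma}f\Big(\frac{\ell_{\alpha_1}(X)}{L},\dots,\frac{\ell_{\alpha_k}(X)}{L}\Big)=\sum_{\kappa_j\leq\theta}c_j(X,\gamma,f)\,L^{h-\kappa_j}+O\big(L^{h-\theta}\big).
\]
\end{theorem}

\begin{remark}
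We do not prove that \eqref{eq:expansion} holds for every $X$ and every $\theta<1$. Nor do we address whether eigenvalues in $(0,1/4)$ exist, or whether their coefficients vanish. The once-punctured torus is left out because its quadratic differentials have no pole at the puncture.
\end{remark}

\textit{Earlier work.} Liu \cite{Liu19} independently found the leading term for simple multi-curves on closed surfaces, and Erlandsson and Souto \cite{ES24} found it for all topological types. On closed surfaces, a power saving was proved by Eskin, Mirzakhani and Mohammadi \cite{EMM22} for simple multi-curves counted by total length. Arana-Herrera \cite{Ara21} proved one for filling multi-curves, including counts by individual components. Both results use exponential mixing of the Teichm\"uller flow \cite{AGY06,AR12}. They give an unspecified exponent and no further terms.

\medskip
\textit{Main ideas of the proof.} In Thurston's shear coordinates, $c(X,\gamma,\bb,L)$ counts the points of the orbit of $X$ in a dilated polytope, up to a boundary layer. The Fourier transform of a polytope is integrable up to logarithms. It therefore suffices to estimate exponential sums over the orbit, provided that nothing is lost as the frequency grows.

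We average these sums over $X$ and unfold them, following Margulis \cite{Mar04} and \cite{Ara20}. That averaging improves lattice point errors goes back to Kendall \cite{Ken48}. Mirzakhani's correspondence between hyperbolic and flat surfaces \cite{Mir08a} turns each average into a matrix coefficient of the Teichm\"uller flow. One of the two observables is discontinuous, but we show that it has half a derivative in $L^2$ along the stable horocycle flow, up to logarithms. The other is a plane wave, whose derivative along the unstable horocycle flow can be traded for a derivative along the geodesic flow. These two facts are just enough to obtain the full decay rate from the Casimir differential equation, in the manner of Ratner \cite{Rat87} and Burger \cite{Bur90}.

\medskip
\textit{Organization of the paper.} Background is collected in \S2, and \S3 contains two estimates for shear coordinates. In \S4 we count orbit points in polytopes. The three theorems are proved in \S5.

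\section{Background material}

\textit{Conventions.} We write $A\lesssim B$ for $A\leq CB$. Constants may depend on data that have been fixed, such as $\gamma$, $\epsilon$, or a compact set $\X\subseteq\T$.

On compact subsets of $\T$, each derivative of $\ell_\alpha$ is $O(\ell_\alpha)$, uniformly in $\alpha$. This follows from Cauchy's estimates for complex length on quasi-Fuchsian space. We also use the upper bound
\begin{equation}\label{eq:upper}
c(X,\gamma,(1,\dots,1),L)\lesssim L^h\qquad(X\in\X,\ L\geq1),
\end{equation}
which holds for every $\gamma$; see \cite{ES22}.

\medskip
\textit{Measured laminations.} Fix a finite filling family $\mathcal B$ of simple closed curves whose intersection numbers embed $\ML$ piecewise linearly in Euclidean space. This gives a size $\|y\|$ and a distance on $\ML$. Call $x\in\ML$ \emph{maximal} if its complementary regions are ideal triangles and once-punctured monogons. Almost every $x$ is maximal and uniquely ergodic for the Thurston measure $\mu_{\mathrm{Thu}}$.

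\medskip
\textit{Quadratic differentials.} Let $\Q$ be the space of marked quadratic differentials, of any area, with simple zeros and a simple pole at each puncture. Recording the vertical foliation $x$ and the horizontal foliation $y$ embeds $\Q$ as an open subset of $\ML\times\ML$. The lamination $x$ is maximal exactly when $(x,y)$ has no vertical saddle connection. If $x$ is maximal and uniquely ergodic, then $(x,y)\in\Q$ for every $y$ that is not a multiple of $x$.

Each point of $\Q$ has a relatively compact neighborhood $U\times W$ on which the real and imaginary parts of the periods identify $U$ and $W$ with convex subsets of $\R^h$. We call it a \emph{box}. In these coordinates $\mu_{\mathrm{Thu}}$ is a multiple of Lebesgue measure, and intersection numbers with closed curves are piecewise linear. The measure $dx\,dy$ descends to the Masur--Veech measure on $\Q/\Mod$, which is finite on sets of bounded area. We use the flows
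\[
g_t(x,y)=(e^{-t}x,e^ty),\qquad v_r(x,y)=(x+ry,y),
\]
and the vector fields $\sH=x\partial_x-y\partial_y$, $\sU=x\partial_y$, $\sV=y\partial_x$. These form a standard $\mathfrak{sl}_2$-triple, and $e^{t\sH}F=F\circ g_{-t}$.

The Casimir operator $\sH^2+2\sH+4\sV\sU$ acts on an irreducible unitary representation by a scalar $u^2-1$. Here $u$ is imaginary, or a non-negative integer, or lies in $(0,1)$. The representation on $L^2(\Q/\Mod)$ is a multiple of the one on the unit area locus. We need two known facts.

\begin{theorem}[\cite{AG13}, Main Theorem]\label{theo:AG}
For each $\epsilon>0$, only finitely many parameters $u\in(\epsilon,1)$ occur in $L^2(\Q/\Mod)$. They are the numbers $1-\kappa_j$ in that interval.
\end{theorem}

\begin{theorem}[Siegel--Veech formula \cite{Vee98,EM01}]\label{theo:SV}
Let $A\subseteq\R^2$ be a Borel set. The set of $q\in\Q/\Mod$ with area in a fixed compact subinterval of $\R_{>0}$ that have a saddle connection with holonomy in $A$ has measure $O(\mathrm{Leb}(A))$.
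\end{theorem}

\textit{Thurston's shear coordinates.} Let $x$ be maximal, and complete it by adding in each monogon the leaf that runs to the puncture. For $Y\in\T$, let $F_x(Y)\in\ML$ be the horocyclic foliation of this completion, with the closed leaves around the cusps removed. Thurston \cite{Thu98} showed that $F_x$ is a homeomorphism from $\T$ onto $\{y\mid(x,y)\in\Q\}$. It satisfies
\begin{equation}\label{eq:lip}
i(\beta,F_x(Y))\leq\ell_\beta(Y),\qquad i(x,F_x(Y))=\ell_x(Y)
\end{equation}
for every closed curve $\beta$. Following \cite{Mir08a}, for $q=(x,y)$ with $x$ maximal we put $\mathsf Y(q):=F_x^{-1}(y)$. This map is $\Mod$-equivariant and does not change when $x$ is scaled.

The map $F_x$ sends $dY$ to a constant multiple of $\mu_{\mathrm{Thu}}$. For $n=0$ this is proved in \cite{SB01}. For $n>0$ it is proved in \cite{PP93} for ideal triangulations, and it extends to $F_x$ as follows. Spinning a triangulation around simple closed curves that approximate $x$ exhibits the completion of $x$ as a Hausdorff limit of ideal triangulations. The horocyclic foliation depends continuously on the maximal lamination and on $Y$. Finally, an embedding that is a locally uniform limit of measure preserving embeddings preserves measure.

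\medskip
\textit{Staircases.} There is a map $\mathsf Y(q)\to q$ that sends the leaves of $x$ isometrically into vertical leaves and the horocyclic leaves into horizontal leaves. It collapses the spikes of each complementary region onto the vertical separatrices of a singularity. The \emph{depth} of a point on a separatrix is its distance $s$ from the singularity. The horocyclic arc that collapses to this point has length $e^{-s}$, or $2e^{-s}$ at a pole.

A \emph{staircase} is a path in $q$ that avoids the singularities and consists of finitely many horizontal segments and segments of non-singular vertical leaves. It lifts to $\mathsf Y(q)$. Vertical segments keep their length. Since geodesic laminations have measure zero, the lift of a horizontal segment has length comparable to $\sum e^{-s}$, summed over its crossings with separatrices.

The holonomy in $\mathsf Y(q)$ of a closed staircase is an ordered product of the following factors; see \cite[\S4]{Thu98} and \cite{Bon96}.
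\begin{itemize}
\item Each vertical segment gives a diagonal matrix, determined by its signed length.
\item Each crossing gives a unipotent matrix $I+O(e^{-s})$. It is determined by $s$, the type of singularity, and the directions of the crossing and of the separatrix.
\item A half-turn is appended if the loop reverses the vertical direction.
\end{itemize}

\section{Estimates for shear coordinates}

\textit{Stability.} The map $\mathsf Y$ jumps when the vertical foliation crosses a saddle connection. The next lemma shows that long saddle connections cause exponentially small jumps. The continuity of Mirzakhani's correspondence is studied in much greater generality by Calderon and Farre \cite{CF24b}.

\begin{lemma}\label{lem:stable}
Let $\X\subseteq\T$ be compact and let $D$ be large in terms of $\X$. Let $(q_r)_{0\leq r\leq1}$ be a path in $\Q$ with constant horizontal foliation, along which there is no vertical saddle connection of length at most $2D$. Suppose that $q_0$ and $q_1$ have no vertical saddle connections and that $\mathsf Y(q_0)\in\Mod\cdot\X$. Then $d(\mathsf Y(q_0),\mathsf Y(q_1))\lesssim e^{-D/2}$.
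\end{lemma}

\begin{proof}
We may assume that $Y:=\mathsf Y(q_0)$ lies in $\X$. Call the initial segments of length $D$ of the vertical separatrices \emph{slits}. They stay embedded and disjoint along the path. Hence there is a homeomorphism $\psi\colon q_0\to q_1$, compatible with the markings, that preserves the horizontal measured foliation and maps slits onto slits.

A \emph{tie} is a horizontal segment that crosses no slit. A \emph{train path} is a path transverse to the horizontal foliation that crosses no slit, and its \emph{height} is its vertical variation. These notions are preserved by $\psi$.

Simple geodesics stay in a part of $Y$ where the injectivity radius is bounded below. Vertical and horizontal leaves meet at most once in the universal cover. So there is $c>0$ such that a spike crosses a horocyclic arc of length at most $c$ at depths that are $c$ apart. If such an arc meets spikes only at depths greater than $D$, its length is $O(e^{-D})$. For large $D$ this is less than $c/2$. It follows that every tie of $q_0$ lifts to an arc of length $O(e^{-D})$, since otherwise the lift would contain a subarc of length in $(c/2,c]$.

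The ties through the tips of the slits cut the complement of the slits into a bounded number of rectangles. We claim that a train path that meets a tie twice has height $\gtrsim1$. A minimal such path in $q_0$ passes through boundedly many rectangles. Straighten it to a staircase with one tie between consecutive rectangles, and close it up along the given tie. This gives a non-trivial loop in $Y$ whose length exceeds the height by $O(e^{-D})$, which proves the claim in $q_0$. By means of $\psi$ it also holds in $q_1$.

The part of a separatrix beyond its slit is a train path. So, in both $q_0$ and $q_1$:
\begin{enumerate}
\item the crossings on any tie satisfy $\sum e^{-s}\lesssim e^{-D}$;
\item a train path of bounded height passes through boundedly many rectangles.
\end{enumerate}

Since $Y\in\X$, its fundamental group is generated by boundedly many closed staircases, each with boundedly many segments and a lift of bounded length. Each of these crosses the slits $O(D)$ times. Apply $\psi$ to one of them, and use (2) to replace the image of each vertical segment by boundedly many vertical segments and ties. We get a staircase in $q_1$. It crosses the slits at the same depths, in the same order and directions, with the same vertical displacements in between.

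By (1), the two holonomy products differ only by factors whose distances from the identity sum to $O(De^{-D})$. All partial products are bounded. So the holonomies of the generators in $\mathsf Y(q_0)$ and $\mathsf Y(q_1)$ differ by $O(De^{-D})$, and the lemma follows.
\end{proof}

\textit{Lengths.} The following is a uniform version of an estimate of Papadopoulos \cite{Pap91}.

\begin{lemma}\label{lem:length}
Let $x$ be maximal, let $K\subseteq\{y\mid(x,y)\in\Q\}$ be compact, and let $\beta$ be a closed curve. If $F_x(Y)\in R\cdot K$ for some $R\geq1$, then
\[
0\leq\ell_\beta(Y)-i(\beta,F_x(Y))\lesssim1 .
\]
\end{lemma}

\begin{proof}
The first inequality is \eqref{eq:lip}. Write $F_x(Y)=Ry$. The surface $(x,y)$ lies in a compact subset of $\Q$, so its flat geodesic in the class of $\beta$ has bounded length and combinatorics. Replace this geodesic by a staircase with boundedly many segments, all of bounded length, and with vertical variation at most $i(\beta,y)+1/R$.

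Each horizontal segment meets each separatrix boundedly often per unit of depth. This remains true in $(x,Ry)$. Hence the horizontal segments lift to arcs of bounded length in $Y$. The vertical ones have total length at most $i(\beta,Ry)+1$.
\end{proof}

\section{Counting orbit points in shear coordinates}

\textit{Setting.} Fix a small $\epsilon>0$, and let $\kappa_0,\dots,\kappa_J$ be the exponents smaller than $1-\epsilon$. For $\sigma\in[1,2]$, let $T_\sigma G(t):=G(t+\sigma)$ and
\[
\D_\sigma:=\prod_{j=0}^J\big(T_\sigma-e^{-\kappa_j\sigma}\big).
\]
This operator annihilates each $e^{-\kappa_jt}$ with $j\leq J$. All estimates below are uniform in $\sigma$. The coefficient of $G(t)$ in $\D_\sigma G(t)$ is bounded away from zero. Solving for $G(t)$ and averaging over $\sigma$ gives, for $G\geq0$,
\begin{equation}\label{eq:avg}
G(t)\lesssim\int_1^2|\D_\sigma G(t)|\,d\sigma+\int_t^{t+2J+2}G(t')\,dt' .
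\end{equation}

Fix a compact set $\X\subseteq\T$, a maximal lamination $x_0$, a box $U\times W$ with $x_0\in U$, and a non-negative $a\in C_c^\infty(W)$. Let $\tau$ be large. For $X\in\X$, choose a probability density $k_\tau(X,\cdot)$ on the ball of radius $e^{-\tau}$ around $X$, of size $O(e^{h\tau})$ and with Lipschitz constant $O(e^{(h+1)\tau})$. For a function $f$ on $W$, put
\[
N(X,f,t):=e^{-ht}\int_\T k_\tau(X,Y)\sum_{\phi\in\Mod}(af)\big(e^{-t}F_{x_0}(\phi^{-1}Y)\big)\,dY .
\]
Since $F_{x_0}$ preserves measure up to a constant, unfolding shows that for every Borel set $A\subseteq\ML$,
\begin{equation}\label{eq:unfold}
\int_\X\int_\T k_\tau(X,Y)\,\#\{\phi\mid F_{x_0}(\phi^{-1}Y)\in A\}\,dY\,dX\lesssim\mu_{\mathrm{Thu}}(A).
\end{equation}

\medskip
\textit{Exponential sums.} For $\xi\in\R^h$, let $e_\xi(y):=e^{\sqrt{-1}\langle\xi,y\rangle}$. The point of the following estimate is that its right side does not depend on $\xi$.

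\begin{proposition}\label{prop:exp}
For $\tau/3\leq t\leq3\tau/2$ and $|\xi|\leq e^{2\tau}$,
\[
\int_\X|\D_\sigma N(X,e_\xi,t)|\,dX\lesssim e^{-(1-2\epsilon)t}.
\]
\end{proposition}

We deduce it from a bound for matrix coefficients. Norms and inner products are those of $L^2(\Q/\Mod)$.

\begin{lemma}\label{lem:matrix}
Let $F_1,G_1,G_2$ be smooth, compactly supported functions with $\sU F_1=\sH G_1+G_2$, and let $F_2,\sV F_2\in L^2$. Put
\[
m(t):=\langle F_1,F_2\circ g_t\rangle,\qquad B:=\|F_1\|\|F_2\|,\qquad B':=(\|G_1\|+\|G_2\|)\|\sV F_2\| .
\]
Then $|\D_\sigma m(t)|\lesssim(B+\sqrt{BB'})(1+t)e^{-(1-\epsilon)t}$ for $t\geq0$.
\end{lemma}

\begin{proof}
Assume $B>0$, and define $s\geq0$ by $e^{2s}=1+B'/B$. Then $e^sB\leq B+\sqrt{BB'}$, so for $t\leq s$ the bound $|m|\leq B$ suffices. For $t\geq s$, decompose the representation into irreducibles. By Cauchy--Schwarz it is enough to prove, in each component, that $|\D_\sigma m(t)|\lesssim A(1+t)e^{-(1-\epsilon)t}$, where
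\[
A:=e^s\|F_1\|\|F_2\|+e^{-s}(\|G_1\|+\|G_2\|)\|\sV F_2\|
\]
is computed in that component.

Let $p(t):=e^tm(t)$, so that $|p(t)|\leq Ae^{t-s}$. Apply the Casimir operator to $F_1$ and use $e^{t\sH}\sV=e^{-2t}\sV e^{t\sH}$. This gives
\[
p''-u^2p=4e^{-t}\langle e^{t\sH}\sU F_1,\sV F_2\rangle=\vartheta_1'+\vartheta_2,
\]
where
\[
\vartheta_1:=4e^{-t}\langle e^{t\sH}G_1,\sV F_2\rangle,\qquad\vartheta_2:=\vartheta_1+4e^{-t}\langle e^{t\sH}G_2,\sV F_2\rangle .
\]
Both $\vartheta_1$ and $\vartheta_2$ are $O(Ae^{s-t})$.

Suppose first that $u$ is imaginary or $0\leq u\leq\epsilon$. A particular solution is
\[
p_0(t)=\int_s^t\Big(\cosh(u(t-r))\,\vartheta_1(r)+\frac{\sinh(u(t-r))}{u}\,\vartheta_2(r)\Big)dr,
\]
and it is $O(A(1+t)e^{\epsilon t})$. The difference $p-p_0$ solves the homogeneous equation and is $O(A)$ on $[s,s+1]$. So it obeys the same bound on $[s,\infty)$, uniformly in $u$.

Now suppose that $u>\epsilon$. A particular solution is
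\[
p_0(t)=\frac12\int_s^\infty e^{-u|t-r|}\big(\mathrm{sgn}(t-r)\,\vartheta_1(r)-\vartheta_2(r)/u\big)\,dr=O(A).
\]
Write $p-p_0=c_+e^{u(t-s)}+c_-e^{-u(t-s)}$. If $u>1$, then $c_+=0$ because $p(t)=O(e^t)$. If $u\leq1$, then $u=1-\kappa_j$ for some $j\leq J$ by Theorem \ref{theo:AG}, and $\D_\sigma$ annihilates the contribution of $c_+$ to $m$. In either case the values on $[s,s+1]$ give $c_-=O(A)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exp}]
We must bound $\int_\X\omega(X)\,\D_\sigma N(X,e_\xi,t)\,dX$ for measurable functions $|\omega|\leq1$. Put
\[
\overline\omega(Y):=\sum_{\phi\in\Mod}\int_\X\omega(X)\,k_\tau(X,\phi Y)\,dX .
\]
This function is bounded and $\Mod$-invariant. It is supported in the orbit of a fixed compact set and has Lipschitz constant $O(e^\tau)$.

\smallskip
\emph{Unfolding and thickening.} Up to a constant factor,
\[
\int_\X\omega(X)\,N(X,e_\xi,t)\,dX=\int_W a(y)\,e_\xi(y)\,\overline\omega\big(\mathsf Y(x_0,e^ty)\big)\,dy .
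\]
For $(x,y)\in U\times W$, the vertical saddle connections of $(x,e^ty)$ have length $\gtrsim e^t$. By Lemma \ref{lem:stable}, replacing $x_0$ by any maximal $x\in U$ changes the integrand by $O(e^\tau\exp(-ce^t))$ for some $c>0$. This error is negligible.

Fix $\chi\in C_c^\infty(U)$ with integral one, and let $I\subseteq\R_{>0}$ be a compact interval containing the areas of the surfaces in the box. Define
\[
F_1(x,y):=\chi(x)\,a(y)\,e_\xi(y),\qquad F_2(q):=\overline\omega(\mathsf Y(q))\,\one_I(\mathrm{Area}(q)).
\]
We regard $F_1$ as a function on $\Q/\Mod$ by summing its translates, which overlap boundedly. It remains to show that
\begin{equation}\label{eq:goal}
\Big|\D_\sigma\int F_1\cdot F_2\circ g_t\Big|\lesssim e^{-(1-2\epsilon)t}.
\end{equation}

\smallskip
\emph{Decomposing $F_2$.} Put $D:=10\tau$. The path from $q$ to $v_rq$ satisfies the hypothesis of Lemma \ref{lem:stable} unless $q$ has a saddle connection with holonomy in
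\[
\{z\mid|\Im z|\leq2D,\ |\Re z|\leq|r|\,|\Im z|\}.
\]
By Theorem \ref{theo:SV}, such $q$ form a set of measure $O(D^2|r|)$. Therefore
\begin{equation}\label{eq:half}
\|F_2\circ v_r-F_2\|\lesssim\tau|r|^{1/2}+e^{-4\tau}.
\end{equation}

Let $A_r$ denote averaging along the flow $v$ against a fixed smooth probability density rescaled to $[-r,r]$. Let $r_*$ be a dyadic number comparable to $e^{-4\tau}$, and write
\[
F_2=A_1F_2+\sum_{\substack{r_*\leq r<1\\ r\text{ dyadic}}}(A_r-A_{2r})F_2+(F_2-A_{r_*}F_2).
\]
By \eqref{eq:half}, the last term has norm $O(\tau e^{-2\tau})$ and can be discarded. The term indexed by $r$ has norm $O(\tau r^{1/2})$, and its $\sV$-derivative has norm $O(\tau r^{-1/2})$. The first term and its $\sV$-derivative have bounded norms. We are left with $O(\tau)$ pieces $F$, each satisfying
\[
\|F\|\lesssim\tau,\qquad\|F\|\,\|\sV F\|\lesssim\tau^2 .
\]

\smallskip
\emph{Decomposing $F_1$.} Let $R:=\langle\xi,y\rangle$. A smooth dyadic partition of unity in $R$ splits $F_1$ into $O(\tau)$ pieces. The first is supported where $|R|\lesssim1$, and for it we put $r=1$. Each other piece is supported where $|R|\asymp r$, for some $1\leq r\lesssim|\xi|$.

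Let $F$ be a piece and put $\Lambda:=(1+|\xi|)/r$. The support of $F$ has measure $O(1/\Lambda)$. For the first piece take $G_1=0$, and for the others take $G_1=-\langle\xi,x\rangle R^{-1}F$. Put $G_2:=\sU F-\sH G_1$.

We have $\sU R=\langle\xi,x\rangle$ and $\sH R=-R$. So for every piece but the first, the terms of $G_2$ in which $e_\xi$ is differentiated cancel. In all cases $G_1$ and $G_2$ are $O(\Lambda)$ on the support of $F$. Hence
\[
\|F\|\lesssim1,\qquad\|F\|\,(\|G_1\|+\|G_2\|)\lesssim1 .
\]

For each pair of pieces, Lemma \ref{lem:matrix} now applies with $B+\sqrt{BB'}\lesssim\tau$. The total is $O(\tau^4e^{-(1-\epsilon)t})$, which proves \eqref{eq:goal}.
\end{proof}

\textit{Polytopes.} Fix non-zero linear forms $w,w_1,\dots,w_l$ on $\R^h$ and a constant $C>0$. For $z\in\R$, $\mathbf z\in\R^l$ and $\eta>0$, consider the slab and the polytope
\[
\Sigma_{z,\eta}:=\{y\mid|w(y)-z|\leq C\eta\},\qquad\Pi_{\mathbf z}:=\{y\mid w_j(y)\leq z_j\text{ for all }j\}.
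\]

\begin{proposition}\label{prop:poly}
For $\tau/2\leq t\leq4\tau/3$ and $\eta=e^{-t}$,
\begin{align}
\int_\X\sup_z N(X,\one_{\Sigma_{z,\eta}},t)\,dX&\lesssim e^{-(1-3\epsilon)t},\label{eq:slab}\\
\int_\X\sup_{\mathbf z}|\D_\sigma N(X,\one_{\Pi_{\mathbf z}},t)|\,dX&\lesssim e^{-(1-3\epsilon)t}.\label{eq:poly}
\end{align}
\end{proposition}

\begin{proof}
Consider the functions $f=\prod_jf_j\circ w_j$, where each $f_j$ is the indicator of an interval of bounded length, smoothed at scale $\eta$ by a fixed kernel. For every $p$, the Fourier transform of $f_j$ satisfies
\[
|\widehat f_j(M)|\lesssim_p E(M):=(1+|M|)^{-1}(1+\eta|M|)^{-p}.
\]
Fourier inversion gives
\[
\sup_f|\D_\sigma N(X,f,t)|\lesssim\int_{\R^l}\big|\D_\sigma N(X,e_{\sum M_jw_j},t)\big|\prod_jE(M_j)\,dM_j .
\]
Integrate over $\X$. Use Proposition \ref{prop:exp} for frequencies up to $e^{2\tau}$. For larger frequencies use \eqref{eq:unfold} and take $p$ large. We obtain
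\begin{equation}\label{eq:smoothed}
\int_\X\sup_f|\D_\sigma N(X,f,t)|\,dX\lesssim\tau^le^{-(1-2\epsilon)t}.
\end{equation}

To prove \eqref{eq:slab}, majorize the indicator of the slab by such a function $f$, supported in a slab of comparable width. Apply \eqref{eq:avg} to $G=N(X,f,\cdot)$. The first term on the right is controlled by \eqref{eq:smoothed}.

For the second term, put $\rho:=|z|+\eta$, which we may assume is $O(1)$. An orbit point contributes for a set of times $t'$ of length $O(\eta/\rho)$. It can contribute only if it lies in $e^tA_\rho$, where $A_\rho$ is the part of a fixed compact set on which $|w|\lesssim\rho$. We have $\mu_{\mathrm{Thu}}(A_\rho)\lesssim\rho$. So by \eqref{eq:unfold}, the supremum over all $z$ with $\rho$ in a given dyadic range has integral $O(\eta)$. There are $O(\tau)$ such ranges, and \eqref{eq:slab} follows.

On the support of $a$, the indicator of $\Pi_{\mathbf z}$ agrees with one of the functions $f$ outside $l$ slabs of width $O(\eta)$. Thus \eqref{eq:poly} follows from \eqref{eq:smoothed} and from \eqref{eq:slab} at the times $t+j\sigma$, $0\leq j\leq J+1$.
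\end{proof}

\section{Counting hyperbolic multi-geodesics}

\textit{Setting.} Fix $\gamma$ and a compact set $\X\subseteq\T$. Keep $\epsilon$ and $\D_\sigma$ as in \S4, and put
\[
\widehat c(X,\bb,t):=e^{-ht}c(X,\gamma,\bb,e^t).
\]
The results of \S1 will be deduced from the following estimate.

\begin{theorem}\label{theo:L1}
For every $B>0$ and all $t\geq0$,
\[
\int_\X\ \sup_{\bb\in[0,B]^k}|\D_\sigma\widehat c(X,\bb,t)|\,dX\lesssim e^{-(1-3\epsilon)t}.
\]
\end{theorem}

To apply Proposition \ref{prop:poly}, we need a fundamental domain for $\Stab(\gamma)$ that is polyhedral, up to a bounded error, in shear coordinates.

\medskip
\textit{A fundamental domain for the stabilizer.} Let $S_\gamma$ be the subsurface filled by $\gamma$. It may be disconnected and may have annular components. Let $P$ be the simple multi-curve formed by the non-peripheral boundary curves of $S_\gamma$, each class taken once, and a pants decomposition of the non-annular components. Call a component of $P$ \emph{inner} if it crosses $\gamma$, and \emph{outer} otherwise.

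The group $\Gamma:=\Stab(\gamma)\cap\Stab(P)$ has finite index in $\Stab(\gamma)$, because $S_\gamma$ contains finitely many simple curves with a given intersection number with $\gamma$. It contains the mapping classes supported off $S_\gamma$, and in particular the twists about outer curves.

Let $\Delta$ be a maximal system of disjoint arcs in $S\setminus P$ with endpoints on $P$. The laminations whose restriction to $S\setminus P$ is supported on $\Delta$ are parametrized, as in Dehn--Thurston coordinates \cite{PH92}, by the weights of the arcs and by twists $t_c$ along the components $c$ of $P$. The Dehn twist about $c$ adds $i(c,y)$ to $t_c$. We consider only those $\Delta$ for which all weights can be positive. They fall into finitely many $\Gamma$-orbits, and the outer twists generate a finite index subgroup of the stabilizer of $\Delta$ in $\Gamma$.

Choose one $\Delta$ in each orbit. Require $0\leq t_c\leq i(c,y)$ for outer curves, and fix the sign of $t_c$ for inner curves in all possible ways. This gives finitely many closed cones $\C\subseteq\ML$, each a piecewise linear image of a convex polyhedral cone. Write $\partial\C$ for the image of the boundary.

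A non-zero lamination in $\C$ that is disjoint from $P$ is a sum of inner curves, so it crosses $\gamma$. A lamination that crosses $P$ also crosses $\gamma$. By compactness,
\begin{equation}\label{eq:proper}
\sum_ii(\gamma_i,y)\gtrsim\|y\|\qquad(y\in\C).
\end{equation}
For each $\C$ choose a maximal, uniquely ergodic lamination $x_\C\notin\C$. Then $i(x_\C,y)\gtrsim\|y\|$ on $\C$.

For $Y\in\T$, let $O(Y)\in\ML$ be the \emph{orthogeodesic foliation} of $P$; see \cite{CF24a}. On $Y\setminus P$ its leaves are unions of fibers of the nearest point projection to $P$, and its transverse measure is length along $P$. They form a weighted arc system that cuts $S\setminus P$ into discs and once-punctured discs. The map $O$ is $\Gamma$-equivariant. Since the projection does not increase lengths,
\begin{equation}\label{eq:O}
i(\beta,O(Y))\leq\ell_\beta(Y)
\end{equation}
for closed curves and for measured laminations $\beta$, with equality for the components of $P$.

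Let $w_\C$ be the reciprocal of the index of the outer twist group in the stabilizer of the arc system of $\C$. For $y=O(Y)$ we have
\begin{equation}\label{eq:fund}
\sum_{\phi\in\Gamma}\sum_\C w_\C\one_{\C\setminus\partial\C}(\phi y)\ \leq\ 1\ \leq\ \sum_{\phi\in\Gamma}\sum_\C w_\C\one_\C(\phi y).
\end{equation}
Indeed, both sums equal $1$ for generic $y$ crossing $P$ in a maximal arc system, and the general case follows by approximation.

\begin{lemma}\label{lem:compare}
There is a constant $C$ with the following property. Let $Y\in\Mod\cdot\X$, let $\C$ be one of the cones, and put $y:=F_{x_\C}(Y)$.
\begin{enumerate}
\item If $O(Y)\in\C$, then $y$ is within distance $C$ of $O(Y)$.
\item If $y\in\C$ is at distance more than $C$ from $\partial\C$, then $O(Y)\in\C\setminus\partial\C$.
\end{enumerate}
In both cases $|\ell_\beta(Y)-i(\beta,y)|\leq C$ for all $\beta\in\mathcal B\cup\{\gamma_1,\dots,\gamma_k\}$.
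\end{lemma}

\begin{proof}
Let $\Delta$ be the arc system of $\C$. We first show that if $O(Y)$ is supported on $\Delta$ in $S\setminus P$, with arbitrary twists, then every fixed closed curve $\beta$ satisfies
\begin{equation}\label{eq:Olength}
\ell_\beta(Y)\leq i(\beta,O(Y))+O(1).
\end{equation}
The flat surface with foliations $(P,O(Y))$ is a union of vertical cylinders glued along ribbon graphs dual to a subset of $\Delta$. The flat geodesic of $\beta$ crosses cylinders $i(\beta,P)$ times. Between crossings, it runs along one cylinder, then along a number of edges bounded in terms of $\beta$ and $\Delta$, and then along the next cylinder. If $\beta$ is disjoint from $P$, it is a closed edge path with boundedly many edges.

Push this geodesic horizontally onto the core curves. We obtain a representative made of arcs of $P$, of total length $i(\beta,O(Y))$, and boundedly many horizontal arcs from $P$ to the ribbon graphs. In $Y$ the latter are shortest paths to $P$. They have bounded length because $Y\in\Mod\cdot\X$, once those entering a cusp are cut off along a horocycle. This proves \eqref{eq:Olength}.

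Suppose $O(Y)\in\C$, and put $R:=\|O(Y)\|\gtrsim1$. By \eqref{eq:lip} and \eqref{eq:Olength}, $\|y\|\lesssim R$. By \eqref{eq:lip} and \eqref{eq:O},
\[
i(x_\C,y)=\ell_{x_\C}(Y)\geq i(x_\C,O(Y))\gtrsim R .
\]
So $y/R$ lies in a compact set that avoids the multiples of $x_\C$, and Lemma \ref{lem:length} applies. Thus both $i(\beta,y)$ and $i(\beta,O(Y))$ equal $\ell_\beta(Y)+O(1)$ for each fixed $\beta$. This proves (1).

Now suppose that $y\in\C$ is far from $\partial\C$. Then Lemma \ref{lem:length} applies to $y$, and every arc of $\Delta$ has large weight in $y$. An arc of $\Delta$ determines a pair of pants in $S\setminus P$. Let $m_1,m_2,m_3$ be the intersection numbers of its boundary curves with a lamination, with $m_j=0$ at a puncture. The weight of the arc in that lamination is
\[
\max\big\{0,\min\{m_1,m_2,\tfrac12(m_1+m_2-m_3)\}\big\}\quad\text{or}\quad\max\big\{0,\tfrac12(m_1-m_2-m_3)\big\},
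\]
according to whether the arc joins the first two boundary curves or joins the first to itself.

Pass from $y$ to $O(Y)$. By \eqref{eq:O} and Lemma \ref{lem:length}, the numbers $m_j$ change by $O(1)$ for the curves that the arc meets, since these belong to $P$. The others increase by at most $O(1)$. So every arc of $\Delta$ has positive weight in $O(Y)$. As $\Delta$ is maximal, \eqref{eq:Olength} applies and shows that $O(Y)$ is at bounded distance from $y$. This proves (2).
\end{proof}

\textit{Reduction to polytopes.}

\begin{proof}[Proof of Theorem \ref{theo:L1}]
By \eqref{eq:upper} we may assume that $t$ is large. Take $\tau:=t$, and let $t'\in[t,t+2J+2]$.

For each $\C$, choose finitely many non-negative smooth functions $a_\nu$, each supported in the second factor of a box around $x_\C$, such that
\[
\sum_{m\in\mathbf Z}\sum_\nu a_\nu(e^my)=1
\]
on a conical neighborhood of $\C\setminus\{0\}$. Let $N_{\C,\nu}$ be the function of \S4 defined by $x_\C$ and $a_\nu$. Put
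\[
\C_\bb:=\{y\in\C\mid i(\gamma_i,y)\leq b_i\text{ for all }i\}.
\]
On the support of $a_\nu$, the cone $\C$ is a finite union of convex polytopes with disjoint interiors, on each of which all the functions $i(\gamma_i,\cdot)$ are linear. So the faces of the sets $e^m\C_\bb$ there are level sets of finitely many fixed linear forms. Define
\[
M(X,\bb,t'):=\frac1{[\Stab(\gamma):\Gamma]}\sum_{\C,\nu}w_\C\sum_{m\leq\tau/h}e^{-hm}N_{\C,\nu}\big(X,\one_{e^m\C_\bb},t'-m\big).
\]
By \eqref{eq:proper}, only terms with $m\geq-O(1)$ are non-zero. So $t'-m$ lies in the range allowed in Proposition \ref{prop:poly}.

We compare $M$ with $\widehat c$. Let $d(X,Y)\leq e^{-\tau}$. Then curves of length $O(e^\tau)$ have the same length on $X$ and on $Y$ up to $O(1)$. Write $c(X,\gamma,\bb,e^{t'})$ as a sum over $\phi\in\Mod/\Gamma$, divided by $[\Stab(\gamma):\Gamma]$, and insert \eqref{eq:fund} at the point $O(\phi^{-1}Y)$. This bounds the count above and below by sums over all $\phi\in\Mod$.

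Apply Lemma \ref{lem:compare} to a compact neighborhood of $\X$. It shows that, in either sum, $\phi$ is counted for the cone $\C$ exactly when $F_{x_\C}(\phi^{-1}Y)\in e^{t'}\C_\bb$, unless this point is within $O(1)$ of one of the faces.

The elements $\phi$ that correspond to scales $m>\tau/h$ send the filling family $\mathcal B$ to curves of length $O(e^{\tau-\tau/h})$. By \eqref{eq:upper} there are $O(e^{(h-1)\tau})$ of them. Averaging over $Y$, we obtain
\[
|\widehat c(X,\bb,t')-M(X,\bb,t')|\lesssim e^{-\tau}+\sum_{\C,\nu,m}e^{-hm}\sum_\Sigma N_{\C,\nu}(X,\one_\Sigma,t'-m),
\]
where $\Sigma$ runs over boundedly many slabs of width $O(e^{m-t'})$ in fixed directions.

Apply \eqref{eq:slab} to the right side, for $t'=t+j\sigma$, and apply \eqref{eq:poly} to $\D_\sigma M$. Overlaps of the polytopes lie in slabs and are also covered by \eqref{eq:slab}. The integral in the statement is therefore
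\[
\lesssim e^{-t}+\sum_{m\geq-O(1)}e^{-hm}e^{-(1-3\epsilon)(t-m)}\lesssim e^{-(1-3\epsilon)t}.\qedhere
\]
\end{proof}

\textit{From differences to expansions.}

\begin{lemma}\label{lem:recurrence}
Let $G\colon\R_{\geq0}\to\R$ be bounded and right continuous. Let $0<\theta<1-\epsilon$ be different from all $\kappa_j$. If $\D_\sigma G(t)=O(e^{-\theta t})$ for $\sigma=1$ and $\sigma=\sqrt2$, then there are constants $c_j$ with
\[
G(t)=\sum_{\kappa_j<\theta}c_je^{-\kappa_jt}+O(e^{-\theta t}).
\]
The implied constant depends on $G$ only through the assumed bounds.
\end{lemma}

\begin{proof}
Solving the linear recurrence with step $\sigma$ gives such an expansion, with bounded, measurable, $\sigma$-periodic functions $p_j^\sigma(t)$ in place of the constants.

Comparing the two expansions shows that $p_0^1(t)-p_0^{\sqrt2}(t)\to0$. Letting $t\to\infty$ through a class modulo $1$ shows that $p_0^1$ also has period $\sqrt2$. The difference is then periodic and tends to zero, so it vanishes. Inductively, $p_j^1=p_j^{\sqrt2}$ for all $j$.

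A measurable function with periods $1$ and $\sqrt2$ is almost everywhere constant. So the expansion holds for almost every $t$, and then for every $t$ by right continuity.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theo:main} and \ref{theo:dim}]
Fix $\gamma$, $\X$ and $\theta$. Choose $\theta'$ with $\theta<\theta'<1-3\epsilon$ such that no $\kappa_j$ lies in $(\theta,\theta']$. Take $B$ large in terms of $J$, and put
\[
E_\sigma(Y,t):=\sup_{\bb\in[0,B]^k}|\D_\sigma\widehat c(Y,\bb,t)|,\qquad E:=E_1+E_{\sqrt2}+\int_1^2E_\sigma\,d\sigma .
\]
We claim that if $X\in\X$ and $d(X,Y)\leq\eta$ with $\eta$ small, then
\begin{equation}\label{eq:spread}
|\D_\sigma\widehat c(X,\bb,t)|\lesssim\eta+E(Y,t)\qquad\big(\bb\in[0,e]^k,\ \sigma\in\{1,\sqrt2\}\big).
\end{equation}
Lengths on $X$ and $Y$ agree up to a factor $e^{\pm C\eta}$. So, for $0\leq j\leq J+1$ and $\bb':=e^{j\sigma}\bb$,
\[
|\widehat c(X,\bb,t+j\sigma)-\widehat c(Y,\bb,t+j\sigma)|\lesssim G(t):=\widehat c(Y,e^{C\eta}\bb',t)-\widehat c(Y,e^{-C\eta}\bb',t).
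\]
Apply \eqref{eq:avg} to $G\geq0$. The first term is $O(E(Y,t))$. In the second term, each multi-curve is counted during a time $O(\eta)$, so that term is $O(\eta)$ by \eqref{eq:upper}. This proves \eqref{eq:spread}.

For large integers $t$, put $\eta_t:=e^{-\theta't}$. Let $Z_t$ be the set of $X\in\X$ such that $E(\cdot,t)>\eta_t$ on the whole ball of radius $\eta_t$ around $X$.

Suppose $X$ lies in only finitely many $Z_t$. By \eqref{eq:spread}, $\D_\sigma\widehat c(X,\bb,t)=O(e^{-\theta't})$ for integer $t$, uniformly in $\bb\in[0,e]^k$. Absorbing the fractional part of $t$ into $\bb$ gives the same bound for real $t$ and $\bb\in[0,1]^k$. Lemma \ref{lem:recurrence} now gives \eqref{eq:expansion}.

By Theorem \ref{theo:L1}, the points near $\X$ where $E(\cdot,t)>\eta_t$ form a set of measure $O(\eta_t^{-1}e^{-(1-3\epsilon)t})$. So a $2\eta_t$-separated subset of $Z_t$ has cardinality
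\[
\lesssim\eta_t^{-h-1}e^{-(1-3\epsilon)t}=\eta_t^{-\delta},\qquad\delta:=h+1-\frac{1-3\epsilon}{\theta'} .
\]
If $\delta<0$, then $Z_t$ is empty for large $t$. Otherwise $\limsup_tZ_t$ has Hausdorff dimension at most $\delta$. Let $\epsilon\to0$ and $\theta'\to\theta$, and take the union over countably many $\gamma$ and $\X$. This proves Theorem \ref{theo:dim}.

For $\theta<1$ the dimension bound is less than $h=\dim\T$, so the exceptional set has measure zero. The coefficients in \eqref{eq:expansion} are unique, hence independent of $\theta$. Letting $\theta\to1$ along a sequence proves Theorem \ref{theo:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:smooth}]
Let $G(X,t)$ be $e^{-ht}$ times the sum in the statement, with $L=e^t$. Then
\[
G(X,t)=(-1)^k\int_{(\R_{\geq0})^k}(\partial_1\cdots\partial_kf)(\bb)\,\widehat c(X,\bb,t)\,d\bb .
\]
By Theorem \ref{theo:L1}, the function $\D_\sigma G(\cdot,t)$ has $L^1$ norm $O(e^{-(1-3\epsilon)t})$ on compact sets. By \eqref{eq:upper} and the derivative bounds for length functions, its $C^r$ norm on compact sets is bounded independently of $t$, for every $r$. Interpolating between the two norms gives
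\[
|\D_\sigma G(X,t)|\lesssim_r\exp\Big(-\frac{r}{r+h}(1-3\epsilon)\,t\Big)
\]
for every $X$. Take $r$ large and $\epsilon$ small, and apply Lemma \ref{lem:recurrence}.
\end{proof}

\begin{thebibliography}{EMM22}

\bibitem[Ara20]{Ara20} F. Arana-Herrera, \emph{Counting hyperbolic multi-geodesics with respect to the lengths of individual components}, arXiv:2002.10906.

\bibitem[Ara21]{Ara21} F. Arana-Herrera, \emph{Effective mapping class group dynamics III: Counting filling closed curves on surfaces}, arXiv:2106.11386.

\bibitem[AG13]{AG13} A. Avila and S. Gou\"ezel, \emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. \textbf{178} (2013), 385--442.

\bibitem[AGY06]{AGY06} A. Avila, S. Gou\"ezel, and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES \textbf{104} (2006), 143--211.

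\bibitem[AR12]{AR12} A. Avila and M. J. Resende, \emph{Exponential mixing for the Teichm\"uller flow in the space of quadratic differentials}, Comment. Math. Helv. \textbf{87} (2012), 589--638.

\bibitem[Bon96]{Bon96} F. Bonahon, \emph{Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form}, Ann. Fac. Sci. Toulouse Math. \textbf{5} (1996), 233--297.

\bibitem[Bur90]{Bur90} M. Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J. \textbf{61} (1990), 779--803.

\bibitem[CF24a]{CF24a} A. Calderon and J. Farre, \emph{Shear-shape cocycles for measured laminations and ergodic theory of the earthquake flow}, Geom. Topol. \textbf{28} (2024).

\bibitem[CF24b]{CF24b} A. Calderon and J. Farre, \emph{Continuity of the orthogeodesic foliation and ergodic theory of the earthquake flow}, preprint, 2024.

\bibitem[ES22]{ES22} V. Erlandsson and J. Souto, \emph{Mirzakhani's curve counting and geodesic currents}, Progress in Mathematics, vol. 345, Birkh\"auser, 2022.

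\bibitem[ES24]{ES24} V. Erlandsson and J. Souto, \emph{On the distribution of the components of multicurves of given type}, arXiv:2403.18544.

\bibitem[EM01]{EM01} A. Eskin and H. Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 443--478.

\bibitem[EMM22]{EMM22} A. Eskin, M. Mirzakhani, and A. Mohammadi, \emph{Effective counting of simple closed geodesics on hyperbolic surfaces}, J. Eur. Math. Soc. \textbf{24} (2022); arXiv:1905.04435.

\bibitem[Ken48]{Ken48} D. G. Kendall, \emph{On the number of lattice points inside a random oval}, Quart. J. Math. \textbf{19} (1948), 1--26.

\bibitem[Liu19]{Liu19} M. Liu, \emph{Length statistics of random multicurves on closed hyperbolic surfaces}, arXiv:1912.11155.

\bibitem[Mar04]{Mar04} G. A. Margulis, \emph{On some aspects of the theory of Anosov systems}, Springer, 2004.

\bibitem[Mir08a]{Mir08a} M. Mirzakhani, \emph{Ergodic theory of the earthquake flow}, Int. Math. Res. Not. (2008), rnm116.

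\bibitem[Mir08b]{Mir08b} M. Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. \textbf{168} (2008), 97--125.

\bibitem[Mir16]{Mir16} M. Mirzakhani, \emph{Counting mapping class group orbits on hyperbolic surfaces}, arXiv:1601.03342.

\bibitem[Pap91]{Pap91} A. Papadopoulos, \emph{On Thurston's boundary of Teichm\"uller space and the extension of earthquakes}, Topology Appl. \textbf{41} (1991), 147--177.

\bibitem[PP93]{PP93} A. Papadopoulos and R. C. Penner, \emph{The Weil--Petersson symplectic structure at Thurston's boundary}, Trans. Amer. Math. Soc. \textbf{335} (1993), 891--904.

\bibitem[PH92]{PH92} R. C. Penner and J. L. Harer, \emph{Combinatorics of train tracks}, Annals of Mathematics Studies, vol. 125, Princeton University Press, 1992.

\bibitem[Rat87]{Rat87} M. Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 267--288.

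\bibitem[SB01]{SB01} Y. S\"ozen and F. Bonahon, \emph{The Weil--Petersson and Thurston symplectic forms}, Duke Math. J. \textbf{108} (2001), 581--597.

\bibitem[Thu98]{Thu98} W. P. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.

\bibitem[Vee98]{Vee98} W. A. Veech, \emph{Siegel measures}, Ann. of Math. \textbf{148} (1998), 895--944.

\end{thebibliography}

\end{document}
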